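\documentclass[11pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\title[Lipschitz density and isometric embeddings]{Sobolev mappings: when is Lipschitz density an isometric invariant of the target?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\vi{\varphi}
\def\lip{{\rm Lip\,}}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\begin{document}

\subjclass[2020]{46E35, 54C20, 53C23}

\sloppy

\begin{abstract}
Let $M$ be a compact manifold of dimension $n\geq 2$. We prove that the density of Lipschitz mappings in $W^{1,p}(M,X)$ is independent of the isometric embedding, for all compact targets $X$, exactly when $p>n$. For $p>n$ Lipschitz mappings are dense for every complete separable target, while one continuum in $\R^4$ is a counterexample for all $M$ and all $1\leq p\leq n$. The method also shows that complete metric spaces with a quadratic isoperimetric inequality are Lipschitz $1$-connected.
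\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $M$ is a compact connected Riemannian manifold of dimension $n$, possibly with boundary, and $1\leq p<\infty$. For a closed manifold $N$, the approximation of mappings in $W^{1,p}(M,N)$ by smooth ones is well understood. It is always possible when $p\geq n$ (Schoen and Uhlenbeck \cite{SU}), and for $p<n$ it is governed by topology (Bethuel \cite{Be}, Hang and Lin \cite{HL}). Heinonen, Koskela, Shanmugalingam and Tyson \cite[Remark~6.9]{HKST} asked what survives for Lipschitz approximation of mappings into a metric space $X$. The known positive results restrict the target: they concern Lipschitz neighborhood retracts \cite{H07}, Lipschitz polyhedra \cite{H09} and Lipschitz $(n-1)$-connected spaces \cite{HS}. Examples without density can be found in \cite{DHLT,H07,HS}.

To measure distances between Sobolev mappings one fixes an isometric embedding $\lambda:X\to V$ into the dual of a separable Banach space. We denote the resulting metric space by $W^{1,p}_\lambda(M,X)$, and we drop $\lambda$ if it is an inclusion. Haj\l{}asz \cite{H11} discovered that the choice of $\lambda$ matters. For $n\geq2$ he found a continuum $X\subset\R^{n+2}$ such that $\lip(S^n,X)$ is dense in $W^{1,n}(S^n,X)$ but not in $W^{1,n}_\kappa(S^n,X)$, where $\kappa$ is the Kuratowski embedding. This example, like its bi-Lipschitz predecessor in \cite{H07}, has $p=n$. In \cite{H07} he suggested that there should be counterexamples for other exponents, and raised the problem of proving positive results for some $p\neq n$.

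\medskip
\noindent
{\sc Question.}
{\em For which $M$ and $p$ is Lipschitz density in $W^{1,p}(M,X)$ an isometric invariant of $X$?}
\medskip

Our main result is a complete answer.

\begin{theorem}
\label{main}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $p>n$ or $n=1$.
\item[(b)] For every compact metric space $X$, the density of $\lip(M,X)$ in $W^{1,p}_\lambda(M,X)$ does not depend on $\lambda$.
\item[(c)] $\lip(M,X)$ is dense in $W^{1,p}_\lambda(M,X)$ for every complete separable metric space $X$ and every $\lambda$.
\end{enumerate}
\end{theorem}

For a smooth target the case $p>n$ is the easy one: mollify and project. In (c) there is no projection, and nothing is known about $X$ except that it contains the image of the given mapping. We therefore change variables in the domain. When $p>n$ we always use continuous representatives.

\begin{theorem}
\label{trunc}
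Let $p>n$, let $X$ be complete and separable, and let $f\in W^{1,p}_\lambda(M,X)$. For all large $t$ there is a $C$-Lipschitz mapping $\Phi_t:M\to M$ such that $f\circ\Phi_t$ is $Ct$-Lipschitz, where $C=C(M,p)$, and
$$
t^p\,|\{x:\,\Phi_t(x)\neq x\}|\to0\quad\mbox{as $t\to\infty$.}
$$
In particular $f\circ\Phi_t\to f$ in $W^{1,p}_\lambda(M,X)$.
\end{theorem}

In the opposite direction, one set serves all manifolds and all remaining exponents, and infinite dimensional spaces are not needed.

\begin{theorem}
\label{example}
There are a compact connected set $X\subset\R^4$ and an isometric embedding $\nu$ of $X$ into a five dimensional normed space such that for every $M$:
\begin{enumerate}
\item $\lip(M,X)$ is dense in $W^{1,p}(M,X)$ for all $1\leq p<\infty$;
\item if $n\geq2$ and $1\leq p\leq n$, then $\lip(M,X)$ is dense neither in $W^{1,p}_\nu(M,X)$ nor in $W^{1,p}_\kappa(M,X)$.
\end{enumerate}
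If (2) is required only for $p\leq2$, one can take $X\subset\R^3$.
\end{theorem}

Since $\nu(X)$ is a bi-Lipschitz copy of $X$ in $\R^5$, condition (a) also characterizes bi-Lipschitz invariance, which settles \cite[Question~2]{H07} for all exponents. We do not know the least possible dimension of the ambient space in Theorem~\ref{example}.

The proof of Theorem~\ref{trunc} also turns Sobolev fillings into Lipschitz ones.

\begin{theorem}
\label{fill}
Let $p>n$, let $X$ be complete and separable, and let $B^n$ be the unit ball. If $f\in W^{1,p}_\lambda(B^n,X)$ is $L$-Lipschitz on $\partial B^n$, then $f|_{\partial B^n}$ has an extension $\overline{B^n}\to f(\overline{B^n})$ with Lipschitz constant at most $C(n,p)(L+\Vert\nabla f\Vert_p)$.
\end{theorem}

Following Lytchak, Wenger and Young \cite{LWY}, we call $X$ {\em Lipschitz $1$-connected} if for some $C$ every $L$-Lipschitz loop $S^1\to X$ has a $CL$-Lipschitz extension to the disc. The space has a {\em quadratic isoperimetric inequality} if for some $C_0$ every Lipschitz loop of length $\ell$ is the trace of a $W^{1,2}$ disc (for instance a Lipschitz disc) of parametrized Hausdorff area at most $C_0\ell^2$. The first property implies the second. The converse is stated as an open problem in \cite{LWY}, where $\alpha$-H\"older extensions, for all $\alpha<1$, are obtained in locally compact geodesic spaces.

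\begin{corollary}
\label{iso}
Every complete metric space with a quadratic isoperimetric inequality is Lipschitz $1$-connected, with a constant depending only on $C_0$.
\end{corollary}

Here is the idea behind the positive results. Truncation of a Sobolev filling at level $t$ leaves holes of total volume about $t^{-p}$, on whose boundaries the Lipschitz constant is about $t$. In order to repeat the procedure without loss, the holes have to be enlarged $t$ times. This requires the volume $t^{n-p}$, which is small. Optimal transport provides each hole with a convex region of the required volume. The region may be long and thin, so we cut the hole into many small ones and distribute them over the region.

Filling by repeated subdivision goes back to Papasoglu \cite{Pa} and is used in \cite{LWY}. There a constant is lost at each step, and the new point is that the rearrangement prevents this loss. It is built from the proximal mapping of a convex function. Such mappings also appear in G\'asp\'ar's recent solution \cite{Ga} of a related problem of Laczkovich; we do not use his results.

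Section~\ref{SM} contains definitions and two lemmas on convergence. In Section~\ref{Ext} we prove an abstract extension theorem, from which Theorems~\ref{trunc} and~\ref{fill} are deduced in Section~\ref{Pos}. Section~\ref{Iso} deals with Corollary~\ref{iso}, and Section~\ref{Neg} with Theorems~\ref{example} and~\ref{main}.

\section{Sobolev mappings into metric spaces}
\label{SM}

Let $V=Y^*$ and let $\{y_i\}$ be a dense sequence in the unit ball of $Y$. A mapping $f\in L^p(M,V)$ belongs to $W^{1,p}(M,V)$ if $\langle f,y_i\rangle\in W^{1,p}(M)$ for all $i$ and
$$
|\nabla f|:=\sup_i|\nabla\langle f,y_i\rangle|\in L^p(M).
$$
The norm is $\Vert f\Vert_p+\Vert\nabla f\Vert_p$, and $W^{1,p}_\lambda(M,X)$ consists of the mappings $f:M\to X$ with $\lambda\circ f\in W^{1,p}(M,V)$. As a set it does not depend on $\lambda$.

Up to an equivalent norm, this is the definition by weak$^*$ derivatives of Creutz and Evseev \cite{CE}. They showed that the derivatives must not be required to be Bochner measurable, and \cite{H11} is to be read with this correction. If $\dim V<\infty$, we get the classical space. Since $\Vert v\Vert=\sup_i\langle v,y_i\rangle$, Morrey's inequality passes from the functions $\langle f,y_i\rangle$ to $f$.

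\begin{lemma}
\label{conv}
Let $f\in W^{1,p}(M,V)$ and let $g_t$ be $Ct$-Lipschitz mappings such that $t^p|\{f\neq g_t\}|\to0$ as $t\to\infty$. If $f$ and the $g_t$ take values in one bounded set, then $g_t\to f$ in $W^{1,p}(M,V)$.
\end{lemma}
{\em Proof.}
Convergence in $L^p$ is clear. By the scalar case, $|\nabla(f-g_t)|=0$ a.e.\ on $\{f=g_t\}$. Hence
$\int_M|\nabla(f-g_t)|^p\leq\int_{\{f\neq g_t\}}(|\nabla f|+Ct)^p\to0$.
\hfill $\Box$

\medskip

For a compact set $X\subset\R^N$, a point $z_0\in X$ and any dense sequence $\{z_i\}$ in $X$, the Kuratowski embedding is $\kappa(z)=(|z-z_i|-|z_0-z_i|)_i\in\ell^\infty$. The next lemma is due to Haj\l{}asz \cite{H11}. We include the argument, since it is written out there only for $X=\R^N$.

\begin{lemma}
\label{kur}
If $f,g\in W^{1,p}(M,X)$, then, with $c=c(M)>0$,
$$
|\nabla(\kappa\circ f-\kappa\circ g)|\geq c\,(|\nabla f|+|\nabla g|)\quad\mbox{a.e.\ on $\{f\neq g\}$.}
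$$
\end{lemma}
{\em Proof.}
Fix a direction $e_k$ in local coordinates. For a.e.\ $x$ the curves $h\mapsto f(x+he_k)$ and $h\mapsto g(x+he_k)$ lie in $X$ and have derivatives $v$, $v'$ at $h=0$. Assume that $f(x)\neq g(x)$, and for $z\in X\setminus\{f(x),g(x)\}$ put
$$
\beta(z)=v\cdot\frac{f(x)-z}{|f(x)-z|}-v'\cdot\frac{g(x)-z}{|g(x)-z|}\,.
$$
Then $\beta(z_i)$ is the $k$th partial derivative of the $i$th coordinate of $\kappa\circ f-\kappa\circ g$, and $\sup_i|\beta(z_i)|=\sup|\beta|$ by continuity. If $v\neq0$, take $z=f(x+he_k)$ and let $h\to0^\pm$. The first term tends to $\mp|v|$, and the second has the same limit from both sides. So $\sup|\beta|\geq|v|$, and by symmetry $\sup|\beta|\geq|v'|$.
\hfill $\Box$

\section{Lipschitz extensions}
\label{Ext}

Cubes in $\R^m$ are closed, with sides parallel to the axes. We write $\ell(Q)$ for the side length, $aQ$ for the concentric cube of side $a\ell(Q)$, and $Q_0=[-1,1]^m$. The maximum norm is $|\cdot|_\infty$, and $\omega_m$ is the volume of the unit ball. Whitney cubes are those of \cite[Chapter~VI]{St}. They are dyadic, the sides of touching cubes differ by a factor of at most $4$, and hence the cubes touching $Q$ cover its $\ell(Q)/4$-neighborhood.

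Let $(Z,d)$ be a metric space. For a continuous $F:Q_0\to Z$ the function
$$
F^\sharp(x)=\sup_{y\neq x}\frac{d(F(x),F(y))}{|x-y|}
$$
is lower semicontinuous. We consider two properties of $Z$.

\begin{enumerate}
\item[$(E_m)$] There is $C$ such that every $L$-Lipschitz mapping from a nonempty closed subset of $\R^m$ into $Z$ has a $CL$-Lipschitz extension to $\R^m$.
\item[$(S_m)$] There are $q>m$ and $A\geq1$ such that every $L$-Lipschitz $\vi:\partial Q_0\to Z$ has a continuous extension $F:Q_0\to Z$ with $F^\sharp\leq AL$ on $\partial Q_0$ and $\Vert F^\sharp\Vert_{L^q(Q_0)}\leq AL$.
\end{enumerate}
Property $(E_0)$ always holds.

\begin{theorem}
\label{ext}
If $Z$ is complete and satisfies $(E_{m-1})$ and $(S_m)$, then it satisfies $(E_m)$, with a constant depending only on $m$ and the constants in the hypotheses.
\end{theorem}

In the rest of the section we assume these hypotheses, and $C$ denotes constants with the same dependence. The hypotheses are not affected by multiplying $d$ by a constant. Thus a statement about $1$-Lipschitz mappings on $\partial Q_0$ applies, after rescaling, to any Lipschitz mapping on the boundary of any cube.

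\begin{lemma}
\label{glue}
Let $U_i$ be disjoint open sets contained in a closed convex set $P\subset\R^m$, and let $P\setminus\bigcup U_i\subset D\subset P$. If $F:D\to Z$ is $L$-Lipschitz on $P\setminus\bigcup U_i$ and on each $D\cap\overline{U_i}$, then it is $L$-Lipschitz.
\end{lemma}
{\em Proof.}
If $x,y\in D$ do not lie in the same $U_i$, cut the segment $[x,y]$ at its first and last points outside $\bigcup U_i$ and add the three estimates.
\hfill $\Box$

\medskip

The next two lemmas are versions of the classical extension over skeleta, cf.\ \cite{Al,LS}. A {\em facet} is a face of dimension $m-1$.

\begin{lemma}
\label{skel}
Let $\mathcal W$ be a family of dyadic cubes with disjoint interiors, in which the sides of touching cubes differ by a factor of at most $4$. Let $S$ be a union of proper faces of these cubes that contains all vertices, and let $F:S\to Z$ be $L_Q$-Lipschitz on $S\cap Q$ for each $Q\in\mathcal W$. Then $F$ extends to $\bigcup\partial Q$ so that $\lip(F|_{\partial Q})\leq C\max L_{Q'}$, the maximum being over the cubes $Q'$ joined to $Q$ by a chain of at most $C$ touching cubes.
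\end{lemma}
{\em Proof.}
Each facet meets boundedly many others, so the facets can be divided into boundedly many classes of pairwise disjoint ones. Let $L_Q^*$ be the maximum of $L_{Q'}$ over the cubes that meet $Q$. It suffices to add one class to $S$ and to recover the hypothesis with $CL_Q^*$ in place of $L_Q$.

For each facet $\sigma$ of the class extend $F|_{S\cap\sigma}$ to $\sigma$ by $(E_{m-1})$, and let $S'$ be the new domain. Two touching cubes both contain some vertex of the smaller one, so $\diam F(S'\cap Q)\leq CL_Q^*\ell(Q)$. The set $S'\cap Q$ is the union of the intersections of $Q$ with the old faces and the new facets. These are boxes with corners in $\frac14\ell(Q)\mathbb Z^m$, and $F$ is $CL_Q^*$-Lipschitz on each of them.

Let $x$ and $y$ lie in two such boxes. If the boxes are disjoint, then $|x-y|\geq\ell(Q)/4$ and we use the bound on the diameter. Otherwise their intersection contains a point $z$ all of whose coordinates lie between those of $x$ and $y$, and we use $|x-z|+|z-y|\leq2|x-y|$.
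\hfill $\Box$

\begin{lemma}
\label{whit}
Let $D\subset\R^m$ be closed and nonempty, and let $\mathcal W$ be the Whitney decomposition of $\R^m\setminus D$. Every $L$-Lipschitz $F:D\to Z$ has a $CL$-Lipschitz extension to $D\cup\bigcup_{Q\in\mathcal W}\partial Q$.
\end{lemma}
{\em Proof.}
Give each vertex the value of $F$ at a nearest point of $D$. Lemma~\ref{skel}, with $L_Q=CL$, yields an extension that is $CL$-Lipschitz on each $\partial Q$. Consequently
$$
d(F(x),F(y))\leq CL\,(|x-y|+\dist(x,D))
$$
for all $x,y$ in its domain. This is sufficient unless $x\in\partial Q$ and $|x-y|<\ell(Q)/4$. In that case $y\in\partial Q$, or $y\in\partial Q'$ for another cube $Q'$ touching $Q$, and we pass through a point of $Q\cap Q'$ as in the previous proof.
\hfill $\Box$

\medskip

Until the proof of Theorem~\ref{ext} we assume that $m\geq2$. A {\em partial filling} of $\vi:\partial Q\to Z$ is a Lipschitz extension $F$ of $\vi$ to $Q\setminus\bigcup_i\inter Q_i$, where the {\em holes} $Q_i\subset Q$ are at most countably many cubes with disjoint interiors. The {\em size} of the hole $Q_i$ is $\ell(Q_i)\lip(F|_{\partial Q_i})$. It is invariant under dilations of the domain.

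We need two kinds of partial fillings. In the first the holes have small total volume. In the second they have small sizes and a simple arrangement.

\begin{lemma}
\label{two}
There are constants $C_1,C_2\geq1$ such that the following holds for every $1$-Lipschitz $\vi:\partial Q_0\to Z$.
\begin{enumerate}
\item[(i)] For $t\geq A$ there is a $C_1t$-Lipschitz partial filling whose holes have total volume at most $(A/t)^q$.
\item[(ii)] Let $\eps=2^{-k}\leq1$ and let $P_j$ be the dyadic cubes of side $\eps$ in $Q_0$. There is a $C(\eps)$-Lipschitz partial filling with the holes $\frac14P_j$, whose sizes are bounded by numbers $s_j$ satisfying
$$
\eps\leq s_j\leq C_2\eps^{1-m/q},\qquad\sum_js_j^m\leq C_2.
$$
\end{enumerate}
\end{lemma}
{\em Proof.}
Let $F$ be given by $(S_m)$. For (i), note that $F$ is $t$-Lipschitz on the closed set $D=\{F^\sharp\leq t\}\supset\partial Q_0$, and $|Q_0\setminus D|\leq(A/t)^q$. Apply Lemma~\ref{whit} to $F|_D$ and restrict the result to $Q_0$.

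For (ii), put $h_j=1+\inf_{P_j}F^\sharp$. Then $\sum\eps^mh_j^q\leq C$ and $\diam F(P_j)\leq C\eps h_j$. Let $S$ consist of $\partial Q_0$ and the vertices of the cubes $P_j$. A vertex inside $Q_0$ is at distance at least $\eps$ from the rest of $S$, so $F$ is $Ch_j$-Lipschitz on $S\cap P_j$. By Lemma~\ref{skel}, $F|_S$ has an extension that is $L_j$-Lipschitz on $\partial P_j$, where $L_j\geq1$ and $\sum\eps^mL_j^q\leq C$. The numbers $s_j=\eps L_j$ satisfy the required inequalities, and the extension is $C(\eps)$-Lipschitz on $\bigcup\partial P_j$. Extend it to $P_j\setminus\inter\frac14P_j$ as a mapping constant along rays from the center of $P_j$, and use Lemma~\ref{glue}.
\hfill $\Box$

\medskip

The following lemma makes room around the holes. It uses Brenier's theorem \cite{Br}: Lebesgue measure on a ball can be pushed forward to any compactly supported measure of the same mass by the gradient of a convex function.

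\begin{lemma}
\label{room}
Let $Q_i\subset Q_0$ be cubes with disjoint interiors, centers $c_i$ and sides $4r_i$. Suppose that $K\geq1$ and $K\sum r_i^m\leq\omega_m$. Then there are disjoint open convex sets $U_i\subset2Q_0$, points $y_i$, and a $C(m)$-Lipschitz mapping
$$
\Theta:\R^m\setminus\bigcup U_i\to\R^m\setminus\bigcup\inter Q_i
$$
such that
\begin{enumerate}
\item[(a)] $B(y_i,r_i)\subset U_i\subset B(y_i,C(m)Kr_i)$ and $|U_i|\geq Kr_i^m$;
\item[(b)] $\Theta(y)=c_i+2r_i(y-y_i)/|y-y_i|_\infty$ for $y\in\partial U_i$;
\item[(c)] $\Theta(y)=y$ for $|y|_\infty\geq3$.
\end{enumerate}
\end{lemma}
{\em Proof.}
We may assume that there is at least one cube. Let $B\subset B(0,1)$ be a ball of volume $K\sum r_i^m$, and let $v$ be a convex function on $B$ whose gradient pushes Lebesgue measure to $\sum Kr_i^m\delta_{c_i}$. As $\nabla v$ is bounded, so is $v$, and
$$
u(x)=\sup_{z\in B}\,(x\cdot z-v(z))
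$$
is a convex $1$-Lipschitz function on $\R^m$. If $\nabla v(z)=c_i$, then the supremum defining $u(c_i)$ is attained at $z$, so $z$ lies in the subdifferential $\partial u(c_i)$. Therefore $|\partial u(c_i)|\geq Kr_i^m$.

Let $\Pi(y)$ be the point at which $x\mapsto u(x)+\frac12|x-y|^2$ is minimal. Thus $\Pi(y)=x$ if and only if $y-x\in\partial u(x)$. Since $\partial u$ is monotone and takes values in the closed unit ball,
\begin{equation}
\label{mon}
(\Pi(y)-\Pi(y'))\cdot(y-y')\geq|\Pi(y)-\Pi(y')|^2,\qquad|\Pi(y)-y|\leq1.
\end{equation}
In particular $\Pi$ is $1$-Lipschitz, and the sets $V_i=\Pi^{-1}(\inter Q_i)$ are disjoint open subsets of $2Q_0$.

Choose $y_i$ in the convex set $\Pi^{-1}(c_i)=c_i+\partial u(c_i)$, and let $N_i$ be the open $r_i$-neighborhood of this set. Put
$$
U_i=N_i\cap B(y_i,C'Kr_i),\qquad C'=\max\{1,m/\omega_{m-1}\}.
$$
If $U_i=N_i$, then $|U_i|\geq Kr_i^m$. Otherwise $U_i$ contains the interior of a cone of height $C'Kr_i$ over an $(m-1)$-dimensional ball of radius $r_i$ centered at $y_i$, and the same bound follows. This proves (a). Note that $|\Pi-c_i|\leq r_i$ on $\overline{U_i}$, so $\overline{U_i}\subset V_i$.

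Let $\tau(s)=\min\{1,(s-1)_+\}$. For $y\in\overline{V_i}\setminus U_i$ put $\tau_i(y)=\tau(|\Pi(y)-c_i|/r_i)$ and
$$
e_i(y)=(1-\tau_i(y))\frac{y-y_i}{|y-y_i|}+\tau_i(y)\frac{\Pi(y)-c_i}{|\Pi(y)-c_i|}\,,
$$
the last term being zero where $\tau_i=0$. This mapping is $C/r_i$-Lipschitz. By (\ref{mon}) with $y'=y_i$, the two unit vectors have a nonnegative inner product, so $|e_i|\geq1/\sqrt2$. Define
$$
\Theta_0=c_i+2r_i\frac{e_i}{|e_i|_\infty}\quad\mbox{on $\overline{V_i}\setminus U_i$},\qquad
\Theta_0=\Pi\quad\mbox{on $\R^m\setminus\bigcup V_i$}.
$$
On $\partial V_i$ we have $\Pi\in\partial Q_i$ and $\tau_i=1$, so the formulas agree. By Lemma~\ref{glue}, $\Theta_0$ is $C(m)$-Lipschitz. It omits every $\inter Q_i$, and it satisfies (b) because $\tau_i=0$ on $\partial U_i$.

Finally let $\Theta(y)=\Theta_0(y)+\tau(|y|_\infty-1)(y-\Pi(y))$. Nothing is changed in $2Q_0$. Outside $2Q_0$ we have $|\Theta(y)-y|\leq1$, so $\Theta(y)\notin\inter Q_0$, and (c) holds.
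\hfill $\Box$

\begin{lemma}
\label{move}
Let $U\subset\R^m$ be bounded, open and convex. Let $T_1,\ldots,T_N$ and $T_1',\ldots,T_N'$ be cubes with sides at least $\delta\diam U$, and assume that within each family the doubled cubes are disjoint and contained in $U$. Then there is a $C(m,\delta)$-bi-Lipschitz homeomorphism $H$ of $\R^m$, equal to the identity outside $U$, which maps each $T_j'$ onto $T_j$ by a similarity.
\end{lemma}
{\em Proof.}
Assume that $\diam U=1$, so $N\leq\delta^{-m}$. Choose points $a_j\in T_j$ and $a_j'\in T_j'$ one after another, each at distance at least $\eta$ from the earlier points and from the lines through two of them. Since $m\geq2$, a comparison of volumes shows that this is possible with some $\eta=\eta(m,\delta)\in(0,\delta)$. Any three of the points span a triangle of area at least $\eta^2/2$. Hence each point is at distance at least $\eta^2$ from every segment joining two others. Put $\zeta=\eta^2/4$.

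A cube of diameter $\zeta$ can be {\em slid} from a center $a$ to a center $b$, $|a-b|\leq1$, as follows. Take the time one map of the vector field $\chi(x)(b-a)$, where $\chi$ is $1/\zeta$-Lipschitz, equals $1$ within distance $\zeta$ of $[a,b]$, and vanishes beyond distance $2\zeta$. This map is $e^{1/\zeta}$-bi-Lipschitz and is a translation on the cube.

Shrink $T_j'$ to the concentric cube of diameter $\zeta$ by a radial homeomorphism supported in $2T_j'$, and slide it to $a_j'$ inside $2T_j'$. When this is done for all $j$, slide the small cubes, one at a time, from $a_j'$ to $a_j$. Each slide is supported in $U$ by convexity, and it fixes the other small cubes by the choice of the points. Finally perform the inverse of the first step for the family $\{T_j\}$.
\hfill $\Box$

\medskip

We can now construct a partial filling that does not increase the Lipschitz constant of the boundary data.

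\begin{proposition}
\label{step}
There is a constant $\Lambda$ such that every $L$-Lipschitz $\vi:\partial Q\to Z$ has a $\Lambda L$-Lipschitz partial filling which is $L$-Lipschitz on the boundary of each hole, and whose holes have sides at most $\ell(Q)/2$.
\end{proposition}
{\em Proof.}
Let $Q=Q_0$ and $L=1$. Since $q>m$, we can fix first $t\geq A$ and then $\eps=2^{-k}$, independently of $\vi$, so that
\begin{equation}
\label{choice}
K(A/t)^q\leq\omega_m\ \mbox{ for }\ K=2C_2(96C_1t)^m,\qquad
12C_1C_2t\,\eps^{1-m/q}\leq\frac1{4\sqrt m}\,.
\end{equation}
Constants in this proof may depend on $t$ and $\eps$. Let $F$ be the partial filling from Lemma~\ref{two}(i), with holes $Q_i$, extended by $F(x)=\vi(x/|x|_\infty)$ outside $Q_0$. By (\ref{choice}), Lemma~\ref{room} applies. The mapping $F\circ\Theta$ is $C$-Lipschitz on $3Q_0\setminus\bigcup U_i$ and equals $\vi(y/3)$ on $\partial(3Q_0)$. We fix $i$ and extend this mapping into $U_i$.

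Let $Q_i'\subset U_i$ be the cube with center $y_i$ and side $r_i/\sqrt m$, and put
$$
F_i(y)=F\Big(c_i+2r_i\frac{y-y_i}{|y-y_i|_\infty}\Big),\qquad y\in\overline{U_i}\setminus\inter Q_i'.
$$
Then $F_i=F\circ\Theta$ on $\partial U_i$, and the hole $Q_i'$ has size at most $4C_1tr_i$. Extend $F_i$ into $Q_i'$ by the rescaled Lemma~\ref{two}(ii). Now $F_i$ is $C$-Lipschitz on $\overline{U_i}\setminus\bigcup_j\inter T_j$. Here the cubes $T_j$ have side $\eps r_i/(8\sqrt m)$, their doubles are disjoint and lie in $U_i$, and the size of $T_j$ is at most $\sigma_j/3$, where $\sigma_j=12C_1tr_is_j$. By (\ref{choice}),
\begin{equation}
\label{sig}
\eps r_i\leq\sigma_j\leq\frac{r_i}{4\sqrt m},\qquad\sum_j(4\sigma_j)^m<2^{-m}Kr_i^m.
\end{equation}

Next we pack cubes of sides $\sigma_j$ into $U_i$. Number them so that $\sigma_1\geq\sigma_2\geq\ldots$ The set $U_i'=y_i+\frac12(U_i-y_i)$ has volume at least $2^{-m}Kr_i^m$, and its $r_i/2$-neighborhood lies in $U_i$ by convexity. By (\ref{sig}) we can successively choose $z_j\in U_i'$ with $|z_j-z_l|_\infty>2\sigma_l$ for all $l<j$. Let $T_j'$ be the cube with center $z_j$ and side $\sigma_j$. The cubes $2T_j'$ are disjoint and contained in $U_i$.

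Since $\diam U_i\leq CKr_i$, Lemma~\ref{move} applies with $\delta$ independent of $i$ and $\vi$, and gives a homeomorphism $H_i$. The mapping $F_i\circ H_i$ is $C$-Lipschitz on $\overline{U_i}\setminus\bigcup_j\inter T_j'$ and agrees with $F\circ\Theta$ on $\partial U_i$. The hole $T_j'$ has side $\sigma_j$ and size at most $\sigma_j/3$, so $F_i\circ H_i$ is $\frac13$-Lipschitz on $\partial T_j'$.

By Lemma~\ref{glue}, $F\circ\Theta$ and the mappings $F_i\circ H_i$ together form a $C$-Lipschitz partial filling in $3Q_0$. Its composition with $y\mapsto3y$ has all the required properties.
\hfill $\Box$

\medskip

{\em Proof of Theorem~\ref{ext}.}
By Lemmas~\ref{whit} and~\ref{glue} it suffices to extend an $L$-Lipschitz $\vi:\partial Q_0\to Z$ to a $CL$-Lipschitz mapping on $Q_0$.

Let $m=1$ and let $F$ be given by $(S_1)$. We have $d(F(a),F(b))\leq(b-a)F^\sharp(x)$ whenever $a\leq x\leq b$. Hence the curve $F$ has length at most $\int F^\sharp\leq2AL$, and we parametrize it with constant speed.

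Let $m\geq2$. Apply Proposition~\ref{step} to $\vi$, then to the boundary of each hole, and so on. The boundary data remain $L$-Lipschitz, so by Lemma~\ref{glue} all the partial fillings obtained are $\Lambda L$-Lipschitz. Each extends the preceding one, and the holes of the $k$th have sides at most $2^{1-k}$. Thus we get a $\Lambda L$-Lipschitz mapping on a dense subset of $Q_0$, and it extends to $Q_0$ because $Z$ is complete.
\hfill $\Box$

\section{Proofs of Theorems~\ref{trunc} and~\ref{fill}}
\label{Pos}

We deform the metric of the domain, in the spirit of David and Semmes \cite{DS}, so that the given Sobolev mapping becomes Lipschitz. Let $p>n$, $\theta=n/p$ and $0\leq G\in L^p(\R^n)$. Define
$$
\mu(x,r)=\max\Big\{1,\ \sup_{R\geq r}\Big(R^{-n}\int_{B(x,R)}G^p\Big)^{1/p}\Big\},\qquad w(x)=\sup_{r>0}\mu(x,r),
$$
and put $\rho(x,r)=r\mu(x,r)$, $\rho(x,0)=0$ and $\Delta(x,y)=\rho(x,|x-y|)$. Inclusions between balls give
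\begin{equation}
\label{rho}
\Big(\frac Rr\Big)^{1-\theta}\leq\frac{\rho(x,R)}{\rho(x,r)}\leq\frac Rr\quad(0<r\leq R),\qquad
\frac{\mu(y,r)}{\mu(x,r)}\leq\Big(1+\frac{|x-y|}r\Big)^\theta.
\end{equation}
On $B(x,r)$ we have $w\leq2\mu(x,r)+C\big(\mathcal M(G^p\chi_{B(x,2r)})\big)^{1/p}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The weak type estimate for $\mathcal M$ therefore yields
\begin{equation}
\label{A1}
r^{-n}\int_{B(x,r)}w^q\leq C(n,p,q)\,\mu(x,r)^q\qquad\mbox{for $1\leq q<p$.}
\end{equation}

Let $d_G(x,y)$ be the infimum of $\sum_i\min\{\Delta(x_i,x_{i+1}),\Delta(x_{i+1},x_i)\}$ over all finite chains $x=x_0,\ldots,x_k=y$. We claim that
\begin{equation}
\label{dG}
\tfrac14\Delta\leq d_G\leq\Delta.
\end{equation}
Only the first inequality needs a proof. Let $r=|x-y|>0$, let $j$ be the first index with $|x_j-x|\geq r$, and put $t_i=\min\{r,|x_{i+1}-x_i|\}$. Then $\sum_{i<j}t_i\geq r$. By (\ref{rho}), for $i<j$ the $i$th term of the sum is at least
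$$
\tfrac12\Delta(x_i,x_{i+1})\geq\tfrac12\rho(x_i,t_i)\geq\tfrac12t_i\mu(x_i,r)\geq\tfrac14t_i\mu(x,r),
$$
and (\ref{dG}) follows. Moreover
$|x-y|\leq d_G(x,y)\leq\max\{|x-y|,\Vert G\Vert_p|x-y|^{1-\theta}\}$,
so $Z_G=(\R^n,d_G)$ is a complete metric space with the Euclidean topology.

\begin{proposition}
\label{ZG}
The space $Z_G$ satisfies $(E_n)$ with a constant depending only on $n$ and $p$.
\end{proposition}
{\em Proof.}
Put $q=(n+p)/2$. By Theorem~\ref{ext} and induction it suffices to verify $(S_m)$ for $1\leq m\leq n$. We use a Whitney extension and average over translations, a familiar device from \cite{HaL}.

Let $\vi:\partial Q_0\to Z_G$ be $L$-Lipschitz, $L>0$. Let $W_k$ be the Whitney cubes of $\inter Q_0$, let $\ell_k=\ell(W_k)$, and let $\eta_k$ be the associated partition of unity. Let $z_k$ be the value of $\vi$ at a point of $\partial Q_0$ nearest to $W_k$. By (\ref{rho}) there is a unique $r_k>0$ with
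$$
\rho(z_k,r_k)=L\ell_k.
$$
If $W_l$ touches $W_k$, then $\rho(z_k,|z_k-z_l|)\leq CL\ell_k$ by (\ref{dG}). Now (\ref{rho}) shows first that $|z_k-z_l|\leq Cr_k$, then that $\rho(z_l,r_k)$ is comparable to $L\ell_l=\rho(z_l,r_l)$, and hence that $r_l$ is comparable to $r_k$. For $\xi\in B^n$ define
$$
F_\xi=\sum_k\eta_k\,(z_k+r_k\xi)\quad\mbox{in $\inter Q_0$},\qquad F_\xi=\vi\quad\mbox{on $\partial Q_0$}.
$$
On $W_k$ we have the Euclidean estimates $|F_\xi-z_k|\leq Cr_k$ and $|DF_\xi|\leq Cr_k/\ell_k$. The first gives $d_G(F_\xi,z_k)\leq CL\ell_k$ on $W_k$, whence
$$
d_G(F_\xi(x),F_\xi(y))\leq CL\,(|x-y|+\dist(x,\partial Q_0)),\qquad x,y\in Q_0.
$$
The second gives, for $x\in W_k$ and $|x-y|<\ell_k/4$,
$$
d_G(F_\xi(x),F_\xi(y))\leq Cw(F_\xi(x))\frac{r_k}{\ell_k}|x-y|.
$$
Thus $F_\xi$ is continuous, $F_\xi^\sharp\leq CL$ on $\partial Q_0$, and $F_\xi^\sharp\leq CL+C(w\circ F_\xi)r_k/\ell_k$ on $W_k$.

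For fixed $x\in W_k$, the mapping $\xi\mapsto F_\xi(x)$ is a similarity with ratio comparable to $r_k$ and with values in $B(z_k,Cr_k)$. By (\ref{A1}),
$$
\int_{B^n}F_\xi^\sharp(x)^q\,d\xi\leq CL^q+C\Big(\frac{r_k\mu(z_k,r_k)}{\ell_k}\Big)^q\leq CL^q.
$$
By Fubini's theorem $\Vert F_\xi^\sharp\Vert_q\leq CL$ for some $\xi$.
\hfill $\Box$

\medskip

In what follows we identify $X$ with the closed set $\lambda(X)\subset V$. If $G=|\nabla f|/t$, then Morrey's inequality gives, with $r=|x-y|$,
\begin{equation}
\label{morrey}
\Vert f(x)-f(y)\Vert\leq Cr^{1-\theta}\Vert\nabla f\Vert_{L^p(B(x,2r))}\leq Ct\,\Delta(x,y).
\end{equation}

{\em Proof of Theorem~\ref{fill}.}
We may assume that $f$ is not constant. Put $f(x)=f(x/|x|)$ for $|x|>1$. There $|\nabla f|\leq L/|x|$, which is $p$-integrable. Let $G=|\nabla f|/t$ with $t=C(L+\Vert\nabla f\Vert_{L^p(B^n)})$. If $C=C(n,p)$ is large enough, then $w=1$ on $\{|x|\geq2\}$, so the inclusion of this set into $Z_G$ is $1$-Lipschitz. Proposition~\ref{ZG} extends it to a $C$-Lipschitz mapping $\Phi:\R^n\to Z_G$. By (\ref{dG}) and (\ref{morrey}), $x\mapsto f(\Phi(2x))$ is the required extension.
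\hfill $\Box$

\medskip

{\em Proof of Theorem~\ref{trunc}.}
We may assume that $M$ is closed. Indeed, otherwise let $\pi$ be the Lipschitz folding map of the double of $M$ onto $M$, apply the result to $f\circ\pi$, and take $\pi\circ\Phi_t|_M$.

Write $|x-y|$ for the Riemannian distance. Let $t>\Vert\nabla f\Vert_p$ and $G=|\nabla f|/t$, and define $\mu$, $w$ and $\Delta$ on $M$ by the same formulas as before. Then (\ref{rho}) and (\ref{morrey}) remain true. Since $\int_MG^p\leq1$, we have $|x-y|\leq\Delta(x,y)\leq C$. The set $E_t=\{w=1\}$ is closed, and the weak type estimate gives
\begin{equation}
\label{weak}
t^p|M\setminus E_t|\leq C\int_{\{|\nabla f|>t/C\}}|\nabla f|^p\to0\quad\mbox{as $t\to\infty$.}
\end{equation}
In particular $\delta_t=\max_x\dist(x,E_t)\to0$. By (\ref{morrey}), (\ref{weak}) and Lemma~\ref{conv}, it suffices to find $\Phi:M\to M$ such that
\begin{equation}
\label{goal}
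\Phi={\rm id}\ \mbox{ on $E_t$},\qquad\Delta(\Phi(x),\Phi(y))\leq C|x-y|.
\end{equation}

Let $B_r=B(0,r)\subset\R^n$. Fix bi-Lipschitz charts $\psi_j:B_4\to M$, $1\leq j\leq N$, such that the sets $\psi_j(\overline{B_1})$ cover $M$. Let $G_j$ be $G\circ\psi_j$ extended by zero, and let $\Delta_j$ be the corresponding function on $\R^n\times\R^n$. For $x,y\in B_3$ the quantities $\Delta_j(x,y)$ and $\Delta(\psi_j(x),\psi_j(y))$ are comparable. Indeed, balls of radius below a fixed threshold stay in the chart and are distorted by a bounded factor, while larger balls contribute at most a constant to $\mu$.

Put $A_0=E_t$ and $A_j=A_{j-1}\cup\psi_j(\overline{B_1})$. The identity satisfies (\ref{goal}) on $A_0$. Suppose that $\Phi$ is defined and satisfies (\ref{goal}) on $A_{j-1}$. It is $C$-Lipschitz and fixes $E_t$, so it moves points by at most $C\delta_t$. Hence for large $t$ the mapping $\psi_j^{-1}\circ\Phi\circ\psi_j$ sends $\overline{B_2}\cap\psi_j^{-1}(A_{j-1})$ into $B_3$, and it is $C$-Lipschitz as a mapping into $Z_{G_j}$.

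Let $\Psi$ be its extension from Proposition~\ref{ZG}. Again $\Psi$ moves the points of $\overline{B_1}$ by at most $C\delta_t$, so $\Psi(\overline{B_1})\subset B_3$ for large $t$. Define $\Phi=\psi_j\circ\Psi\circ\psi_j^{-1}$ on $\psi_j(\overline{B_1})$. Now (\ref{goal}) holds, with a larger constant, if $x,y\in A_j$ both lie in $A_{j-1}$ or both lie in $\psi_j(\overline{B_2})$. For all other pairs $|x-y|$ is bounded from below, and $\Delta\leq C$ suffices. After $N$ steps $\Phi$ is defined on $M$.
\hfill $\Box$

\section{Proof of Corollary~\ref{iso}}
\label{Iso}

Here $X$ need not be separable, and we use the intrinsic Sobolev spaces of \cite{LW,LWY}. Mappings are essentially separably valued, and $|\nabla u|$ is the least function that dominates $|\nabla(\phi\circ u)|$ a.e.\ for every $1$-Lipschitz $\phi:X\to\R$. Let $B$ be the unit disc and $E(u)=\int_B|\nabla u|^2$. All constants depend only on $C_0$. We need the following case of the energy filling inequality of Lytchak and Wenger \cite{LW}.

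\begin{proposition}
\label{energy}
In a complete metric space with a quadratic isoperimetric inequality, every $L$-Lipschitz loop is the trace of some $u\in W^{1,2}(B,X)$ with $E(u)\leq CL^2$.
\end{proposition}

Let $c:S^1\to X$ be $1$-Lipschitz. By Theorem~\ref{fill}, applied to a closed separable subset of $X$, it suffices to find $u$ with trace $c$ and $\Vert\nabla u\Vert_p\leq C$ for some $p=p(C_0)>2$. We follow the higher integrability argument for minimizers in \cite{LW}. Minimizers need not exist in our setting, so, as in \cite{MS}, we use Ekeland's principle instead.

First, if $0<\delta\leq1/2$, then every loop $\gamma\in W^{1,2}(S^1,X)$ is the trace of some $v$ with
\begin{equation}
\label{collar}
E(v)\leq C\delta\int_{S^1}|\gamma'|^2+\frac C\delta\Big(\int_{S^1}|\gamma'|\Big)^2.
\end{equation}
To see this, let $\ell>0$ be the length of $\gamma$ and write $\gamma=\bar\gamma\circ\psi$, where $\bar\gamma$ has constant speed and $\psi:[0,2\pi]\to[0,2\pi]$ is the normalized arc length. Put
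$$
v((1-\delta s)e^{i\alpha})=\bar\gamma((1-s)\psi(\alpha)+s\alpha),\qquad0\leq s\leq1.
$$
On this annulus $|\nabla v|\leq C(|\gamma'|+\ell/\delta)$. The remaining disc is filled by Proposition~\ref{energy}, with energy at most $C\ell^2$.

Now consider the mappings with trace $c$ whose energy does not exceed the constant of Proposition~\ref{energy}, with the distance $|\{u\neq v\}|$. A Cauchy sequence has a subsequence that is eventually constant at almost every point. By lower semicontinuity of the energy, this metric space is therefore complete and $E$ is lower semicontinuous on it. Ekeland's principle \cite{Ek} gives $u$ with trace $c$ and $E(u)\leq C$ such that
\begin{equation}
\label{ek}
E(u)\leq E(v)+|\{u\neq v\}|\quad\mbox{for all $v$ with trace $c$.}
\end{equation}
Extend $u$ by $c(x/|x|)$ outside $B$ and put $g=1+|\nabla u|$, so that $g\leq2$ outside $B$. We claim that for every disc $P=B(x,r)$ with $r\leq1/4$,
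\begin{equation}
\label{RH}
\frac1{|P|}\int_Pg^2\leq\frac{C\delta}{|6P|}\int_{6P}g^2+\frac C\delta\Big(\frac1{|6P|}\int_{6P}g\Big)^2.
\end{equation}
This is obvious if $2P\cap B=\emptyset$. If $2P\subset B$, let $\Omega=B(x,s)$ with $r<s<2r$. Otherwise pick $x'\in S^1\cap2P$ and let $\Omega=B(x',s)\cap B$ with $3r<s<4r$. In both cases $P\cap B\subset\Omega\subset6P$, and $\Omega$ is uniformly bi-Lipschitz equivalent to a disc of radius $r$. By Fubini's theorem we can choose $s$ so that the trace $\gamma$ of $u$ on $\partial\Omega$ is a $W^{1,2}$ loop with
$$
\int_{\partial\Omega}|\gamma'|^k\leq\frac Cr\int_{6P}g^k,\qquad k=1,2.
$$
Replace $u$ in $\Omega$ by the filling (\ref{collar}), transferred to $\Omega$. Then (\ref{ek}) gives (\ref{RH}); the terms of order $r^2$ are absorbed because $g\geq1$.

Gehring's lemma, in the form \cite[Chapter~V, Proposition~1.1]{Gi}, says that (\ref{RH}), with $C\delta$ below an absolute constant, implies $\Vert g\Vert_{L^p(B)}\leq C\Vert g\Vert_{L^2(2B)}$, where $p>2$ and $C$ depend only on the constants in (\ref{RH}). (A covering argument reduces the dilation factor $6$ to the factor $2$ used there.) Fixing such a $\delta$ we obtain $\Vert\nabla u\Vert_{L^p(B)}\leq C$.
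\hfill $\Box$

\section{Proofs of Theorem~\ref{example} and the main Theorem~\ref{main}}
\label{Neg}

As in \cite{H07,H11}, the set $X$ consists of good slices converging to a bad one, joined by a nonrectifiable arc. The bad slice is made from a function used by Haj\l{}asz and Schikorra \cite{HS}:
$$
a(r)=\frac{\sin(\log\log(e/r))}{1+\log\log(e/r)}\quad\mbox{for $0<r<1$},\qquad a(r)=0\quad\mbox{otherwise.}
$$
It is continuous, and the substitution $s=\log\log(e/r)$ shows that it has infinite variation on every interval $[0,r]$. Since $|a'(r)|\leq2/(r\log(e/r))$, we have
\begin{equation}
\label{am}
\int_0^1|a'(r)|^mr^{m-1}\,dr<\infty\quad\mbox{for all $m\geq2$.}
\end{equation}

Let $D=\overline{B(0,4)}\subset\R^3$ and $b=(3,0,0)$. Let $\Sigma$ be the union of the origin and the line $b+\R e_3$, and put $\gamma(x)=a(\dist(x,\Sigma))$. For $j\geq1$ choose a Lipschitz function $\gamma_j$ with $|\gamma_j-\gamma|\leq4^{-j}/8$ on $D$. The {\em slices} are
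$$
S_\infty=\{(x,\gamma(x)):\,x\in D\},\quad
S_j=\{(x,z)\in D\times\R:\,|z-\gamma_j(x)-4^{-j}|\leq4^{-j}/8\}.
$$
The height $h(x,z)=z-\gamma(x)$ vanishes on $S_\infty$ and lies between $\frac34\,4^{-j}$ and $\frac54\,4^{-j}$ on $S_j$. So the slices are the components of their union, which is compact. Each $S_j$, $j<\infty$, contains $S_\infty+4^{-j}e_4$. It is also a Lipschitz retract of $\R^4$: project $x$ to $D$ and truncate $z$.

Let $\xi:[0,1]\to D$ be continuous, with infinite variation on every interval, and put
$$
J=\{(\xi(s),\gamma(\xi(s))+s):\,0\leq s\leq1\},\qquad X=J\cup S_\infty\cup\bigcup_{j\geq1}S_j.
$$
The arc $J$ meets every slice, so $X$ is compact and connected. Every rectifiable curve in $J$ is constant.

\begin{lemma}
\label{slice}
Every $f\in W^{1,p}(M,X)$ is constant a.e.\ or takes values in a single slice a.e.
\end{lemma}
{\em Proof.}
The points of $X$ outside the slices form a relatively open set contained in $J$. A rectifiable curve in $X$ is locally constant on the preimage of this set. Hence it is constant or lies in one slice.

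Define a bounded Borel function on $X$ by $\tilde h=4^{-j}$ on $S_j$, $j<\infty$, and $\tilde h=h$ elsewhere. Its level sets are slices or points, and it is constant along rectifiable curves. By absolute continuity on lines, $\tilde h\circ f$ is constant on almost every coordinate segment of any coordinate cube. So its distributional gradient vanishes, and it is constant a.e.
\hfill $\Box$

\begin{lemma}
\label{bad}
If $n\geq2$ and $1\leq p\leq n$, then there is $f\in W^{1,p}(M,S_\infty)$, with nonconstant first coordinate, which is not in the closure of $\lip(M,S_\infty)$ in $W^{1,p}(M,\R^4)$.
\end{lemma}
{\em Proof.}
Put $m=\max\{2,\lceil p\rceil\}\leq n$. By Sard's theorem there is a smooth mapping $v$ from $M$ (from its double, if $\partial M\neq\emptyset$) into $B^m$ for which $0$ is a regular value attained at an interior point of $M$. If $m=2$, let $u=b+(v,0)$. If $m\geq3$, we use the fact that $\pi_k(S^2)\neq0$ for all $k\geq2$, see \cite{IMW}. We choose a smooth $\alpha:S^{m-1}\to S^2$ that is not null-homotopic, and let $u=|v|\,\alpha(v/|v|)$, with $u=0$ where $v=0$.

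In both cases $u:M\to D$ is Lipschitz, its first coordinate is not constant, and $\dist(u,\Sigma)=|v|$. Near each zero of $v$ there are coordinates $(x',x'')\in\R^m\times\R^{n-m}$ in which $v=x'$. Hence (\ref{am}) gives
$$
f=(u,a(|v|))\in W^{1,m}(M,S_\infty)\subset W^{1,p}(M,S_\infty).
$$

Suppose that $g_k=(u_k,\gamma\circ u_k)\in\lip(M,S_\infty)$ converge to $f$. The set $u_k(M)$ cannot meet both $\Sigma$ and its complement. Otherwise, along some smooth path, $\dist(u_k,\Sigma)$ would run through an interval $[0,r]$, and $\gamma\circ u_k$ would have infinite variation. Since $\dist(u_k,\Sigma)\to|v|$ in $L^p$, it follows that $u_k(M)\cap\Sigma=\emptyset$ for large $k$.

We finish with the classical argument of \cite{SU,BZ}. Use the above coordinates at an interior zero of $v$. By Fubini's theorem, a subsequence of $u_k$ converges to $u$ in $W^{1,p}(\Gamma)$ on some sphere $\Gamma=\{|x'|=r,\ x''={\rm const}\}$. The convergence is uniform, because $p>m-1$ or $p=m-1=1$. So for large $k$ in the subsequence, $u|_\Gamma$ is homotopic in $\R^3\setminus\Sigma$ to $u_k|_\Gamma$. The latter extends to the ball bounded by $\Gamma$, so $u|_\Gamma$ is null-homotopic in $\R^3\setminus\Sigma$. This is false: for $m=2$ it winds once around the line in $\Sigma$, and for $m\geq3$ its radial projection to $S^2$ is $\alpha$.
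\hfill $\Box$

\medskip

{\em Proof of Theorem~\ref{example}.}
To prove (1), by Lemma~\ref{slice} we only need to approximate a mapping $f$ into one slice. If the slice is $S_\infty$, then $f$ is the limit of $f+4^{-j}e_4\in W^{1,p}(M,S_j)$. So let it be $S_j$, $j<\infty$. The usual Lipschitz truncation (see the proof in \cite[Section~6.6.3]{EG}) gives $Ct$-Lipschitz mappings $f_t:M\to\R^4$ with $t^p|\{f\neq f_t\}|\to0$. Compose them with the retraction onto $S_j$ and apply Lemma~\ref{conv}.

To prove (2), take $f$ from Lemma~\ref{bad}. Lemmas~\ref{slice} and~\ref{bad} give the following.
\begin{enumerate}
\item[$(*)$] If $g_k\in\lip(M,X)$ and $g_k\to f$ in $W^{1,p}(M,\R^4)$, then for large $k$ we have $g_k(M)\subset S_{j_k}$ with $j_k<\infty$.
\end{enumerate}

Suppose that Lipschitz mappings $g_k$ converge to $f$ in $W^{1,p}_\kappa(M,X)$. By Lemma~\ref{kur}, $|\nabla(f-g_k)|\leq C|\nabla(\kappa\circ f-\kappa\circ g_k)|$ a.e., so $(*)$ applies. Thus $g_k\neq f$ everywhere for large $k$. Lemma~\ref{kur} now gives $\Vert\nabla(\kappa\circ f-\kappa\circ g_k)\Vert_p\geq c\Vert\nabla f\Vert_p>0$, a contradiction.

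The embedding $\nu$ uses sawtooth functions, as in \cite[Theorem~1.2]{H07}. For $j<\infty$ let $d_j>0$ be the distance from $S_j$ to the union of the other slices. Put $\phi(y)=\dist(y^1,d_j\mathbb Z)$ on $S_j$, where $y^1$ is the first coordinate, and $\phi=0$ on $S_\infty$. Since $0\leq\phi\leq d_j$ on $S_j$, the function $\phi$ is $1$-Lipschitz, and we extend it to a $1$-Lipschitz function on $X$. Then $\nu(y)=(y,\phi(y))$ is an isometric embedding into $\R^4\times\R$ with the norm $\Vert(y,s)\Vert=\max\{|y|,|s|\}$.

If Lipschitz mappings $g_k$ converge to $f$ in $W^{1,p}_\nu(M,X)$, then $(*)$ applies again, and so $|\nabla(\phi\circ g_k)|=|\nabla g_k^1|$ a.e.\ for large $k$. The left side tends to $|\nabla(\phi\circ f)|=0$ in $L^p$, and the right side tends to $|\nabla f^1|\not\equiv0$. This contradiction proves (2).

If $p\leq2$, only $m=2$ occurs in Lemma~\ref{bad}. The whole argument then works with a disc $D\subset\R^2$, $\Sigma=\{0\}$ and $u=v$, and it produces $X\subset\R^3$.
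\hfill $\Box$

\medskip

{\em Proof of Theorem~\ref{main}.}
Clearly (c) implies (b), and (b) implies (a) by Theorem~\ref{example}. By Theorem~\ref{trunc}, (a) implies (c), except in the case $p=n=1$. In that case we may assume, after doubling, that $M$ is a circle and that $f$ is absolutely continuous. Define $E_t$ as in Section~\ref{Pos}; the estimate (\ref{weak}) still holds. Each component $I$ of $M\setminus E_t$ has an endpoint in $E_t$, so the curve $f|_I$ has length at most $\int_I|\nabla f|\leq t|I|$. Also $|\nabla f|\leq t$ a.e.\ on $E_t$. Reparametrizing every $f|_I$ with constant speed, we obtain a $t$-Lipschitz mapping into $f(M)$ that equals $f$ on $E_t$. Lemma~\ref{conv} now gives (c).
\hfill $\Box$

\end{document}
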